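\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rea}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\En}{\mathcal{E}}

\begin{document}

\title{Flexibility of the complex Monge--Amp\`ere equation\\ up to the H\"older exponent $1-1/n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study distributional solutions of class $C^{1,\alpha}$ to complex Monge--Amp\`ere equations on a compact K\"ahler manifold of dimension $n\ge4$, without assuming plurisubharmonicity. These equations are meaningful for $\alpha>1-2/n$. We prove that their solutions are dense in $C^1$ for every $\alpha<1-1/n$. In this range, Calabi's uniqueness theorem fails, and the K\"ahler--Einstein equation is solvable on every Fano manifold. We also prove that Futaki's obstruction remains valid for $\alpha>1-1/(n+1)$. The threshold for flexibility is therefore $1-1/n+O(1/n^2)$.
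\end{abstract}

\section{Introduction}\label{sec:intro}

Two central problems of K\"ahler geometry, prescribing the volume form and finding a K\"ahler--Einstein metric, lead to an equation
\begin{equation}\label{cma}
(\omega+dd^cu)^n=F(u)
\end{equation}
on a compact K\"ahler manifold $(X,\omega)$ of complex dimension $n$. Classical solutions are scarce. If $F$ is a fixed smooth volume form with the right total mass, there is exactly one up to a constant~\cite{yau}. On a Fano manifold with nonzero Futaki invariant, the K\"ahler--Einstein equation has none~\cite{futaki}. However, the left-hand side of~(\ref{cma}) is a well-defined distribution for every $u\in C^{1,\alpha}(X)$ with $\alpha>1-2/n$, whether or not $\omega+dd^cu$ is positive. Our aim is to find out how large $\alpha$ must be before the equation constrains such functions.

We call the equation \emph{flexible} in $C^{1,\alpha}$ if its solutions of that class are dense in $C^1(X)$. Theorem~\ref{thm:main} shows that it is flexible for all $\alpha<1-1/n$ when $n\ge4$. Theorem~\ref{thm:futaki} shows that the same assertion is false for $\alpha>1-1/(n+1)$. Questions of this kind have a substantial history for equations that are quadratic in the Hessian, which we review after fixing notation.

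\paragraph{Notation.} The manifold $X$ is connected and $dd^c=i\partial\bar\partial$. The \emph{rank} of a real $(1,1)$-form $h$ is the rank of its Hermitian matrix. A real surface is \emph{isotropic} for $h$ if $h$ pulls back to zero on it, and \emph{totally real} if none of its tangent planes is a complex line. We write $G^t$ for the closed $t$-neighborhood of a set $G$, and we set $\dist(x,\emptyset)=\infty$. We fix a finite holomorphic atlas whose charts extend beyond their closures. For a function or form $A$, the number $|D^kA|(x)$ is the largest norm of the $k$th derivatives of its coefficients in the charts containing $x$.

\paragraph{Summary of existing results.}
\begin{enumerate}
\item Lewicka and Pakzad~\cite{lp} proved that $C^{1,\alpha}$ very weak solutions of $\det D^2u=f$ in the real plane are dense in $C^0$ for $\alpha<1/7$. Cao and Sz\'ekelyhidi~\cite{cs} reached $1/5$, and Cao, Hirsch, and Inauen~\cite{chi} reached $1/3$.
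\item Li and Qiu~\cite{lq} constructed very weak solutions of the real $2$-Hessian equation, and Cao and Wang~\cite{cw} treated the planar Lagrangian mean curvature equation. The work closest to ours is that of Dinew and Myga~\cite{dm}, who applied convex integration to the complex $2$-Hessian equation on domains. In $\CC^2$ this is the complex Monge--Amp\`ere equation. All of these equations are quadratic, as is the Monge--Amp\`ere system studied in higher dimensions in~\cite{lew,chil}.
\item For the real Hessian determinant in $\R^n$, Baer and Jerison~\cite{bj} showed that $2-2/n$ derivatives are what is needed to define it as a distribution. Liu, Mal\'y, and Pakzad~\cite{lmp} approximated given functions by functions whose Hessian minors vanish almost everywhere, which is a different notion of solution.
\end{enumerate}

\paragraph{New results.} We address two questions that these papers leave open.
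\begin{enumerate}
\item We prove flexibility for complex Monge--Amp\`ere equations of every degree $n\ge4$, on every compact K\"ahler manifold, up to the exponent $1-1/n$. This is the exponent beyond which an $n\times n$ determinant of first derivatives of $C^{0,\alpha}$ functions is a distribution~\cite{bn}. Its value at $n=2$ is the exponent $1/2$ that has been proposed as the threshold for isometric immersions~\cite{gromov}.
\item We locate the threshold for this class of equations in the interval $[1-\frac1n,\,1-\frac1{n+1}]$.
\end{enumerate}
We do not determine where in this interval the threshold lies, and our construction does not cover $n=2,3$. The solutions are in general not $\omega$-plurisubharmonic, so they do not define K\"ahler metrics.

\paragraph{Structure of the paper.} Section~\ref{sec:operator} defines the distributional operator, Section~\ref{sec:blocks} collects the ingredients of the construction, Section~\ref{sec:flex} proves flexibility, and Section~\ref{sec:obstruction} proves the obstruction.

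The construction rests on one estimate. Write the error of an approximate solution $v$ as $dd^cS$, where $S$ is a $(2n-2)$-form that we call the \emph{stress}. Normalize so that $S$ and $h=dd^cv$ have size one. We show that a perturbation with Hessian of size about $K$ can reduce the error to about $K^{-n}$ in a norm of order $-2$. Perturbations supported in thin pipes around complex lines can cancel any stress, but their interaction with the background leaves an error of size $|h||S|/K$. Most of the work goes into making the product $|h||S|$ small before the pipes are inserted. We first arrange that $S\wedge h=0$. This lets us concentrate $S$ near totally real isotropic surfaces, along which $v$ can be made almost pluriharmonic. A small stress is left behind, and we repeat the procedure on it at finer scales.

\paragraph{Additional comments.} The iteration follows the general pattern of convex integration used in~\cite{lp,chi}. The pipes are modeled on the Mikado flows of Daneri and Sz\'ekelyhidi~\cite{ds}. Lemma~\ref{lem:flat} uses almost holomorphic extension from totally real submanifolds, as in H\"ormander and Wermer~\cite{hw}, and the coloring argument in Lemma~\ref{lem:tracefree} is a simple instance of Donaldson's~\cite{don}. Integrating a linearization along a segment and measuring the result in a norm of order $-2$, as in~(\ref{variation}) below, is also how Gawlik and Neunteufel~\cite{gn} estimate errors in scalar curvature.

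\section{The distributional Monge--Amp\`ere operator}\label{sec:operator}

We allow arbitrary lower-order terms. Let
\[
P(u)=\sum_{j=0}^n\Omega_j\wedge(dd^cu)^j,
\]
where $\Omega_n=1$ and each $\Omega_j$ is a smooth closed real $(n-j,n-j)$-form. This includes $(\omega+dd^cu)^n$. Estimates on $\Omega_j$ always refer to $j<n$.

\subsection{Variation and extension}

Differentiating $P(u+tw)$ and integrating over $t$ gives
\begin{equation}\label{variation}
P(u+w)-P(u)=dd^c\big(w\,T(u,w)\big),\qquad T(u,w)=\int_0^1\sum_{j=1}^nj\,\Omega_j\wedge\big(dd^c(u+tw)\big)^{j-1}dt,
\end{equation}
because $T(u,w)$ is closed. In particular $\int_XP(u)=\int_X\Omega_0$.

For a distribution $E$ of top degree, let $\|E\|_{-2}$ be the least constant such that
\[
|\langle E,\phi\rangle|\le\|E\|_{-2}\int_X|D^2\phi|\,\omega^n,\qquad\forall\phi\in C^\infty(X).
\]
Then $\|dd^cS\|_{-2}\le C\|S\|_{L^\infty}$. Since the Green operator is bounded on $L^\infty$, we also have $\|E\|_{-2}\le C\|E\|_{L^\infty}$ whenever $\int_XE=0$. Adding an exact form to a $(2n-2)$-form $S$ does not change $dd^cS$. Replacing $S$ by its $(n-1,n-1)$-component changes neither $dd^cS$ nor $S\wedge h$, for any $(1,1)$-form $h$. We make this replacement tacitly whenever we define a new stress.

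Let $u\mapsto u_\epsilon$ be a mollification, defined by a partition of unity and convolution with an even kernel. For $0<\alpha\le1$ and $k\ge2$,
\begin{equation}\label{moll}
\|u-u_\epsilon\|_{C^0}\le C\epsilon^{1+\alpha}\|u\|_{C^{1,\alpha}},\qquad\|u_\epsilon\|_{C^k}\le C_k\epsilon^{1+\alpha-k}\|u\|_{C^{1,\alpha}}.
\end{equation}

\begin{lemma}\label{lem:extension}
If $u\in C^{1,\alpha}(X)$ and $\alpha>1-2/n$, then $P(u_\epsilon)$ converges to a distribution $P(u)$, and
\begin{equation}\label{rate}
\|P(u)-P(u_\epsilon)\|_{-2}\le C(1+\|u\|_{C^{1,\alpha}})^n\,\epsilon^{2-n(1-\alpha)}.
\end{equation}
If $u_q\to u$ uniformly and $(u_q)$ is bounded in $C^{1,\alpha}$, then $P(u_q)\to P(u)$.
\end{lemma}
\begin{proof}
For $\epsilon/2\le\epsilon'\le\epsilon$, formulas~(\ref{variation}) and~(\ref{moll}) bound $\|P(u_\epsilon)-P(u_{\epsilon'})\|_{-2}$ by $C(1+\|u\|_{C^{1,\alpha}})^n\epsilon^{1+\alpha}\epsilon^{(n-1)(\alpha-1)}$. Summing over dyadic scales gives~(\ref{rate}). The last assertion follows from~(\ref{rate}) and the continuity of $u\mapsto P(u_\epsilon)$ on $C^0$.
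\end{proof}

\begin{definition}
A function $u\in C^{1,\alpha}(X)$ with $\alpha>1-2/n$ is a \emph{solution} of $P(u)=F(u)$ if this identity holds with $P(u)$ defined by Lemma~\ref{lem:extension}.
\end{definition}

By the last assertion of the lemma, the definition does not depend on the mollification.

\subsection{Scaling}\label{sec:scaling}

To work \emph{at scale $r$} means to replace each chart $z$ by $z/r$ and the metric $\omega$ by $\omega/r^2$, and to compute all distances, derivatives, and norms accordingly. The transition maps then have bounded derivatives of all orders, and their second derivatives are $O(r)$.

To \emph{rescale by $(\rho,M)$} means to pass from scale $r$ to scale $\rho r$, and to divide $v$ by $M\rho^2$, each $\Omega_j$ by $(M\rho^2)^{n-j}$, and $S$, $f$, and $E$ by $(M\rho^2)^n$. This preserves the relation $dd^cS=P(v)-f$. It multiplies sizes by the following factors:
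\[
\begin{array}{c|c|c|c|c|c}
|D^kv|&|D^kdd^cv|&|D^k\Omega_j|&|D^kf|&|D^kS|&\|E\|_{-2}\\ \hline
\rho^{k-2}M^{-1}&\rho^kM^{-1}&\rho^kM^{j-n}&\rho^kM^{-n}&\rho^{k-2}M^{-n}&\rho^{-2}M^{-n}
\end{array}
\]
For $0<\ell\le1$ and a positive number or function $a$, we write
\[
A=O_\ell(a)\quad\text{if}\quad|D^kA|\le C_k\,a\,\ell^{-k}\text{ for every }k\ge0.
\]
Constants, and the meaning of ``sufficiently small,'' may depend on $X$, on the constants in the hypotheses, and on the integers $N$ and $J$ introduced below. They never depend on $r$, on the parameters $\mu,\delta,K$, or on the set $G$.

\section{Building blocks}\label{sec:blocks}

We work at a sufficiently small scale $r$.

\subsection{Disjoint tubes}

Let $R:X\to(0,1]$ have Lipschitz constant at most $1/100$. An \emph{$R$-net} is a maximal family of points $x_i$ for which the balls $B(x_i,R_i/3)$ are disjoint, where $R_i=R(x_i)$. The balls $B(x_i,R_i)$ cover $X$. Each ball $U_i=B(x_i,10R_i)$ meets a bounded number of the others, all of comparable radius. There is a partition of unity $\chi_i=O_{R_i}(1)$ with $\chi_i\ge0$, $\supp\chi_i\subset B(x_i,2R_i)$, and $\chi_i=1$ on $B(x_i,R_i/4)$. On $B(x_i,10)$ we use coordinates $z_i$, obtained from a chart by a complex affine map, that are centered and unitary at $x_i$. They distort lengths by a factor $1+O(r)$.

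\begin{lemma}\label{lem:sep}
Let $p<n$. Attach to each $x_i$ a bounded number of real $p$-dimensional subspaces $E_\iota\subset\CC^n$, and let $\pi_\iota:U_i\to E_\iota^\perp\cong\R^{2n-p}$ be the orthogonal projection in the coordinates $z_i$. Let $\tau_i>0$ satisfy $\tau_i\le C\tau_j$ whenever $U_i$ meets $U_j$. There is a constant $\eta>0$ with the following property. If $r\le\eta\tau_i$ for all $i$, then in each cube $Q$ of the grid of side $\tau_i$ in $E_\iota^\perp$ one can choose a ball $B_{\iota,Q}$ of radius $\eta\tau_i$ so that all of the sets $\pi_\iota^{-1}(B_{\iota,Q})$ are pairwise disjoint.
\end{lemma}
\begin{proof}
Join distinct indices $\iota$ and $\iota'$, attached to $x_i$ and $x_j$, by an edge if $U_i$ meets $U_j$. This graph has bounded degree, so we can color its edges by a bounded set of positive integers, with adjacent edges colored differently.

Consider an edge $e=\{\iota,\iota'\}$. The transition from $z_i$ to $z_j$ is affine up to $O(r)$. Two $p$-dimensional subspaces of $\R^{2n}$ lie in a common hyperplane. Hence there are affine functions $a_e$ on $E_\iota^\perp$ and $a_e'$ on $E_{\iota'}^\perp$, with gradients of length comparable to $1$, such that
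\[
|a_e\circ\pi_\iota-a_e'\circ\pi_{\iota'}|\le Cr\quad\text{on }U_i\cap U_j.
\]
If $e$ has color $k$, put $\tau_e=\epsilon^k\min(\tau_i,\tau_j)$, where $\epsilon$ is a small constant. We require that $a_e/\tau_e\in[0,\frac14]+\mathbb Z$ on the balls of $\iota$, and that $a_e'/\tau_e\in[\frac12,\frac34]+\mathbb Z$ on the balls of $\iota'$. This gives disjointness as soon as $Cr<\tau_e/4$.

Any ball of radius $C\tau_e$ contains a ball of radius $\tau_e/C$ on which the requirement from $e$ holds. If $\epsilon$ is small, we can therefore start in the interior of $Q$ and meet the requirements of all edges at $\iota$ in order of increasing color, passing to a smaller ball each time. The last ball has radius at least $\eta\tau_i$.
\end{proof}

\subsection{Profiles with prescribed energy}

For a real function $\psi\in C_c^\infty(\CC^m)$, let $\En(\psi)=\int\psi\,(dd^c\psi)^m$. This quantity is invariant under translations and dilations of $\CC^m$, and it is additive over disjoint supports.

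\begin{lemma}\label{lem:profile}
If $m\ge2$ and $U\subset\CC^m$ is a nonempty open set with $U=-U$, then $\En$ takes every real value on the even functions in $C_c^\infty(U)$.
\end{lemma}
\begin{proof}
On $\R^m$ let $c_0=\pm\cos(x_1+\dots+x_m)$, $c_j=\cos x_j$, and $p=\sum_{j=0}^mc_j$. The Cauchy--Binet formula gives $\det D^2p=(-1)^m\sum_i\prod_{j\ne i}c_j$, so
\[
(-1)^mp\det D^2p=(m+1)\prod_{j=0}^mc_j+\sum_{i\ne k}c_k^2\prod_{j\ne i,k}c_j.
\]
Each term of the last sum has mean zero, since it involves $m$ independent phases and at least one cosine occurs to the first power. The first term has mean $\pm(m+1)2^{-m}$. Take an even, nonzero, nonnegative $\beta\in C_c^\infty(U)$ and set $\psi_\lambda=\beta(z)p(\lambda\Rea z)$. As $\lambda\to\infty$, $\lambda^{-2m}\En(\psi_\lambda)$ tends to a positive multiple of the mean of $p\det D^2p$. Thus $\En$ takes both signs, and homogeneity finishes the proof.
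\end{proof}

\subsection{Isotropic surfaces}

In this subsection, $h=O_1(1)$ is a closed real $(1,1)$-form on the unit ball of $\CC^n$ with $|h(0)|\ge c>0$. For a map $y$ into $\R^{2n-2}$, we write $dy=dy^1\wedge\dots\wedge dy^{2n-2}$.

\begin{lemma}\label{lem:foliation}
There are a constant $R_0>0$ and a bounded number of charts $(t_\iota,y_\iota)$ centered at $0$, with image $\{|t|<R_0\}\times\{|y|<R_0\}\subset\R^2\times\R^{2n-2}$, such that the charts and their inverses are $O_1(1)$ and the following hold:
\begin{enumerate}[label=(\roman*)]
\item The last $2n-3$ components of $y_\iota$ form the orthogonal projection along a three-dimensional linear subspace $E_\iota$.
\item The level sets of $y_\iota$ are isotropic for $h$ and uniformly totally real.
\item Every $(2n-2)$-form $S=O_1(1)$ that satisfies $S\wedge h=0$ and is supported in a sufficiently small ball about $0$ equals $\sum_\iota s_\iota\,dy_\iota$, where $s_\iota=O_1(1)$ and $\supp s_\iota\subset\supp S$.
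\end{enumerate}
\end{lemma}
\begin{proof}
Choose a unitary basis $e_1,\dots,e_n$ that diagonalizes $h(0)$. Put $f_k=ie_k$ and $h_k=h(0)(e_k,f_k)$, and order the basis so that $|h_1|$ is largest. Consider the real bivectors
\begin{align*}
&a\wedge b,&&a\in\{e_1,f_1\},\ b\in\{e_k,f_k\},\ k\ge2,\\
&(e_1+a)\wedge b,&&a\in\{e_j,f_j\},\ b\in\{e_k,f_k\},\ 2\le j<k,\\
&(2e_1+e_k)\wedge\Big(f_k-\frac{h_k}{2h_1}f_1\Big),&&k\ge2.
\end{align*}
They are annihilated by $h(0)$. Together with $e_1\wedge f_1$, they arise from the standard basis of $\Lambda^2\R^{2n}$ by a bounded unitriangular transformation. They therefore form a uniformly nondegenerate basis of the annihilator of $h(0)$.

Let $\xi\wedge\xi'$ be one of them. The vectors $\xi,\xi'$ are uniformly independent over $\CC$; in the third case this uses $|h_k/h_1|\le1$. Choose $\xi''\in\{e_1,f_1\}$ with $|h(0)(\xi,\xi'')|\ge|h_1|$, and let $E$ be the real span of $\xi,\xi',\xi''$. Near $0$, the vector field
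\[
Y=h(\xi,\xi')\xi''+h(\xi',\xi'')\xi+h(\xi'',\xi)\xi'
\]
is bounded away from zero and spans the kernel of $h|_E$. Moreover $Y(0)$ lies in the span of $\xi,\xi'$. By the flow box theorem, there is a function $y^1$ with $Yy^1=0$ such that $dy^1(0)$ vanishes on $\xi,\xi'$ and equals $1$ on $\xi''$. Let the other components of $y$ be the projection along $E$, and complete the chart with two linear functions $t$. Each tangent plane of a level set of $y$ lies in $E$ and contains $Y$, so it is isotropic. At $0$ it is the span of $\xi,\xi'$. This proves (i) and (ii) for small $R_0$.

The forms $dy_\iota$ satisfy $dy_\iota\wedge h=0$, and at $0$ they are a uniformly nondegenerate basis of the hyperplane $\{S:S\wedge h=0\}$. They remain so nearby, which proves (iii).
\end{proof}

\begin{lemma}\label{lem:flat}
After reducing $R_0$, the following holds for each of these charts, each $|p|<R_0/2$, each integer $N\ge1$, and all sufficiently small $\mu$. On the tube $\{|t|<R_0/2,\ |y-p|<\mu\}$ there is a real function $q$ with
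\[
q=O_\mu(\mu^2),\qquad h-dd^cq=O_\mu(\mu^N).
\]
\end{lemma}
\begin{proof}
Write $h=dd^c\varphi$ on the ball of radius $1/2$, with $\varphi=O_1(1)$. Let $\gamma(t)$ parametrize the disc $\Sigma=\{y=p\}$. For a smooth function $a(t)$, put
\[
\tilde a(t+is)=\sum_{|\beta|\le N+2}\partial^\beta a(t)\frac{(is)^\beta}{\beta!},\qquad\text{so that}\quad\bar\partial\tilde a=O(|s|^{N+2}).
\]
Complete $\partial_1\gamma,\partial_2\gamma$ to a complex basis with constant vectors $b_3,\dots,b_n$, and set $\Phi(\zeta)=\tilde\gamma(\zeta_1,\zeta_2)+\sum_{k\ge3}\zeta_kb_k$. For small $R_0$, the map $\Phi$ has an inverse $\Phi^{-1}=O_1(1)$ on a neighborhood of fixed width of $\Sigma\cap\{|t|\le R_0/2\}$, and $\bar\partial\Phi^{-1}$ vanishes to order $N+2$ on $\Sigma$.

Since $\Sigma$ is isotropic, the one-form $\gamma^*(2\partial\varphi)$ is closed. It equals $da$ for a complex function $a$ with $\Rea a=\varphi\circ\gamma$. Let $a_k=2\partial\varphi(b_k)\circ\gamma$ and
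\[
H=\Big(\tilde a+\sum_{k\ge3}\zeta_k\tilde a_k\Big)\circ\Phi^{-1}.
\]
Then $\bar\partial H$ vanishes to order $N+2$ on $\Sigma$. At points of $\Sigma$, the covectors $dH$ and $2\partial\varphi$ are complex linear and agree on a complex basis, so they are equal. Hence $q=\varphi-\Rea H=O_1(1)$ vanishes to second order on $\Sigma$, and $h-dd^cq=dd^c\Rea H$ vanishes there to order at least $N$. Taylor's theorem gives the estimates.
\end{proof}

\section{Flexibility}\label{sec:flex}

Let $F$ be a map from $C^0(X)$ to the real $2n$-forms with $L^\infty$ coefficients. We assume that $F$ is Lipschitz on bounded sets and that $\int_XF(u)=\int_X\Omega_0$ for all $u$.

\begin{theorem}\label{thm:main}
Let $X$ be a compact K\"ahler manifold of dimension $n\ge4$, and let
\[
1-\frac2n<\alpha<1-\frac1n.
\]
Then the solutions $u\in C^{1,\alpha}(X)$ of $P(u)=F(u)$ are dense in $C^1(X)$.
\end{theorem}

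If $X$ is Fano and $\omega\in2\pi c_1(X)$, let $\nu$ be a volume form whose Ricci form is $\omega$. The K\"ahler--Einstein equation is
\begin{equation}\label{ke}
(\omega+dd^cu)^n=e^{-u}\nu.
\end{equation}

\begin{corollary}\label{cor:main}
Let $n$ and $\alpha$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[label=(\roman*)]
\item For every bounded $2n$-form $f$ with $\int_Xf=\int_X\omega^n$, the $C^{1,\alpha}$ solutions of $(\omega+dd^cu)^n=f$ are dense in $C^1(X)$.
\item On every Fano manifold, the $C^{1,\alpha}$ solutions of~(\ref{ke}) are dense in $C^1(X)$ modulo constants.
\end{enumerate}
\end{corollary}

Part (ii) follows by taking $F(u)=e^{-u}\nu\int\omega^n/\int e^{-u}\nu$ and then adding a constant to the solution.

We will deduce the theorem from the following estimate. From now on, $n\ge4$.

\begin{proposition}\label{prop:stage}
For every $\epsilon>0$ there is an $A\ge2$ such that the following holds for all sufficiently large $K$. Suppose that, at a scale $r\le K^{-A}$,
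\[
dd^cS=P(v)-f,\qquad dd^cv,\ S=O_1(1),\qquad f,\ \Omega_j=O_1(K^{-A}).
\]
Then there is a smooth function $w$ with $\|w\|_{C^2}\le K^{1+\epsilon}$ and $\|P(v+w)-f\|_{-2}\le K^{-n+\epsilon}$.
\end{proposition}

\subsection{Concentration of the stress}

Our first step moves most of the stress into a set where $dd^cv$ is very small. It will be applied repeatedly, so it must leave intact the set $G$ produced by earlier applications.

\begin{proposition}\label{prop:level}
Fix an integer $N\ge1$. Let $\mu$ be sufficiently small, $W=\log(1/\mu)$, and $r\le\mu^2$. Let $G\subset X$ be closed, and let $v,S,f$ be smooth with $dd^cS=P(v)-f$. Put $h=dd^cv$, and assume that
\begin{align*}
&h=O_1(1)\text{ on }X,&&S=O_1(1)\text{ on }X\setminus G,\\
&h=O_1(\mu^{(n+1)N})\text{ on }G^{4W},&&f,\ \Omega_j=O_1(\mu^{(n+1)N})\text{ on }X.
\end{align*}
Then there are smooth $w$ and $S'$, a closed set $G'\supset G^{2W}$, and a constant $c>0$ such that:
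\begin{enumerate}[label=(\roman*)]
\item $dd^cS'=P(v+w)-f$, and $w=0$, $S'=S$ near $G$.
\item $\|w\|_{C^2}\le C$ and $dd^c(v+w)=O_\mu(1)$.
\item $S'=O_\mu(1)$ on $X\setminus G$, and $S'=O_\mu(\mu)$ on $X\setminus G'$.
\item $dd^c(v+w)=O_\mu(\mu^N)$ on $(G')^{c\mu}$.
\end{enumerate}
\end{proposition}

To prove it, we introduce the weight
\[
m=\exp\Big(-N\min\big\{W,\ (4W-\dist(\cdot,G))_+\big\}\Big).
\]
It equals $\mu^N$ on $G^{3W}$ and $1$ outside $G^{4W}$, and it lies between these values everywhere. Since $\log m$ is $N$-Lipschitz, $m$ varies by a bounded factor on balls of bounded radius. The hypotheses imply that
\begin{equation}\label{weighted}
h,\ f,\ \Omega_j,\ dd^cS=O_1(m^{n+1})\quad\text{on }X.
\end{equation}
We will twice use the compactly supported Poincar\'e lemma: a top-degree form that is $O_\ell(a)$, has integral zero, and is supported in a ball of radius $C\ell$ has a primitive that is $O_\ell(a\ell)$ and is supported in a slightly larger ball.

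\begin{lemma}\label{lem:tracefree}
There are $w_1=O_1(m)$ and a stress $S_1$, with $S_1=O_1(1)$ on $X\setminus G$, such that $dd^cS_1=P(v+w_1)-f$, and $w_1=0$, $S_1=S$ near $G$. Outside $G^{W+10}$, the form $h_1=h+dd^cw_1$ satisfies
\[
|h_1|\ge cm,\qquad S_1\wedge h_1=0.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:profile}, there is a $\Psi\in C_c^\infty(\{|z|<1/8\})$ on $\CC^n$ that equals $|z|^2$ on a small ball and has $\En(\Psi)=0$: cut off $|z|^2$ and cancel its energy in a surrounding annulus. Choose a nonzero $\Psi'\ge0$, compactly supported in the small ball, such that $\Psi_t=\Psi+t\Psi'$ satisfies $dd^c\Psi_t\ge\frac12dd^c|z|^2$ there for $|t|\le1$. Since $\frac d{dt}\En(\Psi_t)=(n+1)\int\Psi'(dd^c\Psi_t)^n>0$, we have
\begin{equation}\label{signs}
\En(\Psi_{-1})<0<\En(\Psi_1).
\end{equation}

Take a $1$-net, put $m_i=m(x_i)$, and call $i$ \emph{active} if $\dist(x_i,G)\ge W$. Let $\beta$ be a cutoff equal to $1$ on $\{|z|\le3\}$ and supported in $\{|z|\le4\}$. We set
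\[
w_1=\sum_{i\text{ active}}m_i\big(\Lambda\Psi_{t_i}+\beta H_i\big)(z_i).
\]
We will choose a large constant $\Lambda$, then Hermitian quadratic forms $H_i$ with $|H_i|\le1$, and finally numbers $t_i\in[-1,1]$.

\emph{Choice of $\Lambda$.} The stress $\tilde S=S+w_1T(v,w_1)$ satisfies $dd^c\tilde S=P(v+w_1)-f$. Because $S$ has type $(n-1,n-1)$,
\begin{equation}\label{flux}
\tilde S\wedge h_1=d\big(d^cw_1\wedge S-w_1\,d^cS\big)+g,\qquad g=S\wedge h+w_1\,dd^cS+w_1T(v,w_1)\wedge h_1.
\end{equation}
The function $\Psi_{t_j}(z_j)$ is supported where $\chi_j=1$. So for active $i$, the integral $\int\chi_ig$ is independent of $t_j$ for $j\ne i$, and~(\ref{weighted}) gives
\begin{equation}\label{fluxint}
\int\chi_ig=m_i^{n+1}\big(\Lambda^{n+1}\En(\Psi_{t_i})+O(\Lambda^n)\big),
\end{equation}
uniformly in all of the choices. By~(\ref{signs}), we can fix $\Lambda$ so large that~(\ref{fluxint}) has opposite signs at $t_i=\pm1$, and so that $h_1\ge m_i\,dd^c|z_i|^2$ on the support of $\Psi'(z_i)$ for all choices.

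\emph{Choice of $H_i$.} Temporarily set all $t_i=0$. Let $Z$ be the set of forms of rank at most one. We arrange that $h_1/m_i$ has distance at least $c$ from $Z$ on $B(x_i,2)$ for each active $i$. Divide the active indices into a bounded number of classes, so that the $U_i$ within a class are disjoint. Start with all $H_i=0$ and treat one class at a time.

When $i$ is treated, the current form $h_1/m_i$ is bounded and Lipschitz on $B(x_i,2)$. A form $H_i$ is \emph{bad} if $h_1(x)/m_i+dd^cH_i$ lies within $\tau$ of $Z$ for some $x\in B(x_i,2)$. The ball is covered by $C\tau^{-2n}$ balls of radius $\tau$, and a bounded part of $Z$ by $C\tau^{-(2n-1)}$ such balls. The bad forms with $|H_i|\le1$ therefore have measure at most
\[
C\tau^{n^2-(4n-1)}\le C\tau,
\]
since $n\ge4$. Given $\sigma\in(0,1]$, we can thus find $|H_i|\le\sigma$ that is not bad for $\tau=c\sigma^{n^2}$. For each successive class, take $\sigma$ so small that the distances obtained earlier lose at most half of their value in total. There are boundedly many classes, so the final distance is bounded below by a constant.

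\emph{Choice of $t_i$.} By the intermediate value theorem, we can choose $t_i$ so that $\int\chi_ig=0$ for every active $i$. This changes $h_1$ only on the supports of the $\Psi'(z_i)$, where $h_1/m$ is uniformly positive. Thus $h_1/m$ stays uniformly away from $Z$ outside $G^{W+2}$.

\emph{Correction of the stress.} For active $i$, write $\chi_ig=dV_i$, where $V_i=O_1(m_i)$ is supported in $B(x_i,3)$. Outside $G^{W+2}$ only active $\chi_i$ are nonzero. So~(\ref{flux}) shows that $\tilde S\wedge h_1=dV$ there, with
\[
V=d^cw_1\wedge S-w_1\,d^cS+\sum_{i\text{ active}}V_i=O_1(m).
\]
If $h_1$ has rank at least two, it is not decomposable, so $a\mapsto a\wedge h_1$ is injective on one-forms. By duality, $B\mapsto B\wedge h_1$ maps $(2n-3)$-forms onto $(2n-1)$-forms. The solution of $B\wedge h_1=V$ of least norm is therefore smooth and $O_1(1)$ outside $G^{W+2}$. Take a cutoff $\theta=O_1(1)$ that vanishes on $G^{W+3}$ and equals $1$ outside $G^{W+9}$, and put $S_1=\tilde S-d(\theta B)$. Outside $G^{W+10}$ we get $S_1\wedge h_1=dV-d(B\wedge h_1)=0$.
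\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:level}]
Take an $R$-net, where $R$ is a sufficiently small constant, and now call $i$ active if $\dist(x_i,G)\ge2W$. For such $i$, apply Lemma~\ref{lem:foliation} to $h_1/m(x_i)$ in the coordinates $z_i$ to get
\[
\chi_iS_1=\sum_\iota s_\iota\,dy_\iota,\qquad s_\iota=O_1(1),\qquad\supp s_\iota\subset B(x_i,2R).
\]
Since $3<n$, Lemma~\ref{lem:sep} applies to the subspaces $E_\iota$ with $\tau_i=\mu$. Adjoining the variable $y_\iota^1$, we obtain in each cube $Q$ of the grid of side $\mu$ in $\R^{2n-2}$ a ball $B(p_{\iota,Q},\eta\mu)$ such that the tubes
\[
\{x\in U_i:\ |y_\iota(x)-p_{\iota,Q}|<\eta\mu\}
\]
are pairwise disjoint.

We first concentrate the stress in these tubes. Let $\kappa_\iota=O_\mu(1)$ be a sum of bumps on $\R^{2n-2}$, one for each $Q$, supported in $B(p_{\iota,Q},\eta\mu/4)$ and having integral $|Q|$. Compare each bump with the corresponding member of a grid-periodic smooth partition of unity and apply the Poincar\'e lemma. This gives $(1-\kappa_\iota)\,dy=d\gamma_\iota$ with $\gamma_\iota=O_\mu(\mu)$. After pulling back by $y_\iota$, we have
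\begin{equation}\label{concentrate}
s_\iota\,dy_\iota=s_\iota\kappa_\iota\,dy_\iota-ds_\iota\wedge\gamma_\iota+d(s_\iota\gamma_\iota).
\end{equation}

Next we remove $h_1$ from the tubes. For each tube that meets $B(x_i,4R)$, Lemma~\ref{lem:flat} provides $q_{\iota,Q}=O_\mu(m\mu^2)$ with $h_1-dd^cq_{\iota,Q}=O_\mu(\mu^N)$. Let $\theta_{\iota,Q}=O_\mu(1)$ be a cutoff supported in the intersection of the tube with $B(x_i,4R)$ and equal to $1$ on the \emph{core}
\[
\{x\in B(x_i,3R):\ |y_\iota(x)-p_{\iota,Q}|<\eta\mu/2\}.
\]
Set $w_2=-\sum\theta_{\iota,Q}\,q_{\iota,Q}=O_\mu(m\mu^2)$ and $w=w_1+w_2$. Define
\begin{align*}
S'&=\sum_{i\text{ inactive}}\chi_iS_1+\sum_\iota s_\iota\kappa_\iota\,dy_\iota-\sum_\iota ds_\iota\wedge\gamma_\iota+w_2T(v+w_1,w_2),\\
G'&=G^{2W+1}\cup\bigcup_\iota\supp(s_\iota\kappa_\iota).
\end{align*}
Property (i) follows from~(\ref{variation}) and~(\ref{concentrate}), and (ii) follows from the bounds on $w_1$ and $w_2$. The first two sums in $S'$ are $O_\mu(1)$ off $G$ and vanish off $G'$. The remaining terms are $O_\mu(\mu)$. This gives (iii). Finally, for small $c$, the set $(G')^{c\mu}$ lies in the union of $G^{3W}$ and the cores. On $G^{3W}$ we have $dd^c(v+w)=O_\mu(m)$ and $m=\mu^N$. On a core, disjointness of the tubes gives $dd^c(v+w)=h_1-dd^cq_{\iota,Q}$. This proves (iv).
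\end{proof}

\subsection{Cancellation of the stress}

The next proposition cancels a stress that is large only where the background is nearly pluriharmonic.

\begin{proposition}\label{prop:pipes}
Let $\delta$ be sufficiently small, let $r\le\delta^2$, and let $L:X\to[\delta,1]$ be $1$-Lipschitz. Suppose that $v$ and $S$ are smooth and
\[
|D^kS|\le L^{1-k}\quad(k=0,1,2),\qquad|dd^cv|+\sum_{j<n}|\Omega_j|\le\frac{\delta^{1-1/n}}L.
\]
Then there is a smooth $w$ with $\|w\|_{C^2}\le C\delta^{-1/n}$ and $\|P(v+w)-P(v)+dd^cS\|_{-2}\le C\delta$.
\end{proposition}
\begin{proof}
Take an $R$-net with $R=L/100$. Put $M=\delta^{-1/n}$, $L_i=L(x_i)$, and $\ell_i=c\sqrt{\delta L_i}$, where $c=1/(200n)$. Then $\ell_i\le R_i/(2n)$ and $M^n\ell_i^2=c^2L_i$.

Fix $n^2$ unitary splittings $z=(t,y)\in\CC\times\CC^{n-1}$ whose forms $dy$ are a basis of the real $(n-1,n-1)$-forms. They exist because Hermitian matrices of rank one span all Hermitian matrices. In the coordinates $z_i$, write $\chi_iS=\sum_\iota s_\iota\,dy_\iota$, so that $|D^ks_\iota|\le CL_i^{1-k}$ for $k\le2$. Apply Lemma~\ref{lem:sep} to the complex lines $\{y_\iota=0\}$ with $\tau_i=\ell_i$.

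Fix $\iota$, drop the indices $i$ and $\iota$, and consider a grid cube $Q$ that meets $\{|y|\le3R\}$. Inside the ball $B_{\iota,Q}$, choose disjoint balls of radius $\eta'\ell$ centered at the vertices $p_0,\dots,p_{2n-2}$ of a regular simplex, where $\eta'>0$ is a constant. The barycentric coordinates $\lambda_k$ of this simplex are bounded on $Q$. Define
\[
b_k(t)=-\frac1{M^n\ell^{2n}}\int_Qs(t,y)\lambda_k(y)\,dy.
\]
Then $b_k$ is supported in $\{|t|\le3R\}$ and $|D^jb_k|\le C_0L^{-j}$ for $j\le2$. Let $\beta=O_R(1)$ equal $1$ on $\{|t|\le3R\}$ and be supported in $\{|t|\le4R\}$. The functions
\[
a_{k,+}=\beta\,(2C_0+b_k)^{1/n},\qquad a_{k,-}=\beta\,(2C_0)^{1/n}
\]
are smooth, satisfy $|D^ja_{k,\pm}|\le CL^{-j}$ for $j\le2$, and obey $a_{k,+}^n-a_{k,-}^n=b_k$. By Lemma~\ref{lem:profile}, there are even functions $\psi_\pm$ with disjoint supports in the unit ball of $\CC^{n-1}$ and $\En(\psi_\pm)=\pm1$. We define the pipes
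\[
w_{Q,k}=M\ell^2\sum_\pm a_{k,\pm}(t)\,\psi_\pm\Big(\frac{y-p_k}{\eta'\ell}\Big),
\]
and we let $w$ be the sum of all pipes. Their supports are disjoint, so $\|w\|_{C^2}\le CM$ and $(dd^cw)^n$ is the sum of the forms $(dd^cw_{Q,k})^n$.

We claim that
\begin{equation}\label{mainterm}
\|(dd^cw)^n+dd^cS\|_{-2}\le C\delta.
\end{equation}
The form on the left is the sum, over all $\iota$ and $Q$, of
\[
E_Q=\sum_k(dd^cw_{Q,k})^n+1_Q(y)\,dd^c_ts\wedge dy,
\]
which is supported in $\{|t|\le4R\}\times Q\subset U_i$. The $tt$, $ty$, and $yy$ entries of the Hessian of a pipe are bounded by $CM\ell^2/L^2$, $CM\ell/L$, and $CM$, respectively. Hence $|E_Q|\le CM^n\ell^2/L^2+C/L\le C/L$.

For compactly supported functions $a(t)$, $\psi(y)$ and a smooth function $\phi(t)$, integration by parts gives
\[
\int\phi\,\big(dd^c(a\psi)\big)^n=\int a\psi\,dd^c\phi\wedge\big(dd^c(a\psi)\big)^{n-1}=\En(\psi)\int_\CC a^n\,dd^c\phi.
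\]
So the integral of $(dd^cw_{Q,k})^n$ over the variable $y$ is $M^n\ell^{2n}dd^cb_k$. This form is also even in $y-p_k$. For an affine function $A(y)$, the integral of $AE_Q$ over $y$ is therefore
\[
\int_Q\Big(A(y)-\sum_kA(p_k)\lambda_k(y)\Big)dd^c_ts\;dy=0.
\]
Thus, for each $t$, we may subtract any affine function of $y$ from a test function $\phi\in C^\infty(X)$. The second-order Poincar\'e inequality on $Q$ yields
\[
\Big|\int\phi\,E_Q\Big|\le\frac{C\ell^2}L\int_{\{|t|\le4R\}\times Q}|D^2\phi|.
\]
Since $\ell^2/L\le\delta$ and the $U_i$ have bounded overlap, summation proves~(\ref{mainterm}).

It remains to bound the interaction with the background. By~(\ref{variation}),
\[
P(v+w)-P(v)-(dd^cw)^n=dd^c(wT'),\qquad T'=T(v,w)-(dd^cw)^{n-1}.
\]
Every term of $T'$ is a product of either $dd^cv$ or a lower-order coefficient $\Omega_j$ with at most $n-2$ factors bounded by $CM$. On a pipe, we get
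\[
|wT'|\le CM\ell^2\cdot\frac{\delta^{1-1/n}}L\cdot M^{n-2}\le C\delta.
\]
Together with~(\ref{mainterm}), this completes the proof.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Proposition~\ref{prop:stage}]
Choose an integer $J\ge n(n+1)/\epsilon$, and put
\[
\mu=K^{-n/J},\quad W=\log\frac1\mu,\quad\rho_j=\Big(\frac\mu{W^2}\Big)^j,\quad M_j=\Big(\frac{W^4}\mu\Big)^{j/n},\quad N_j=2J(n+1)^{J-1-j}.
\]
Note that $M_j^n\rho_j^2=\mu^j$. Take $A=2n(n+1)^J$, so that $K^{-A}=\mu^{(n+1)N_0}$.

Start with $(v_0,S_0,G_0)=(v,S,\emptyset)$. For $j=0,\dots,J-1$, rescale by $(\rho_j,M_j)$, apply Proposition~\ref{prop:level} with $N=N_j$, and scale back to obtain $(v_{j+1},S_{j+1},G_{j+1})$. Let us check that the conclusions of one step give the hypotheses of the next. The two differ by a rescaling by $(\rho_1,M_1)$, where $\rho_1\le\mu$, $M_1\ge1$, and $M_1^n\rho_1^2=\mu$. So (ii) and (iii) become the required $O_1(1)$ bounds. Since $4W\rho_1\le c\mu$ and $N_j=(n+1)N_{j+1}$, (iv) becomes the required bound on $G^{4W}$. The bounds on $f$ and on the lower-order coefficients only improve.

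From here on, all sizes refer to the original scale $r$. Put $\delta=\rho_J$ and
\[
L(x)=\min_{0\le j\le J}\big(\rho_j+\dist(x,X\setminus G_j)\big).
\]
This function is $1$-Lipschitz and takes values in $[\delta,1]$. Off $G_J$ it equals $\delta$. On $G_{j+1}\setminus G_j$ we have $\rho_{j+1}\le L\le\rho_j$, because $G_i$ contains the $\rho_{j+1}$-neighborhood of $G_{j+1}$ for $i\ge j+2$. By (i), $S_J=S_{j+1}$ near $G_{j+1}$. So (iii) gives
\[
|D^kS_J|\le C\mu^j(\mu\rho_j)^{-k}\ \text{ on }G_{j+1}\setminus G_j,\qquad|D^kS_J|\le C\mu^J\delta^{-k}\ \text{ off }G_J.
\]
Now $\mu^j=W^{2j}\rho_j$, and any fixed power of $W$ is $o(1/\mu)$. For large $K$ it follows that
\begin{equation}\label{finalS}
|D^kS_J|\le\mu^{-3}L^{1-k}\quad\text{on }X,\qquad k=0,1,2.
\end{equation}
By (ii), $\|v_J-v\|_{C^2}\le CM_J$ and $|dd^cv_J|\le CM_J$. By (iv) at the last step, $|dd^cv_J|\le CM_J\mu^{2J}\le CM_J\delta$ on $G_J$. Since $M_J=W^{2J/n}\delta^{-1/n}$, we obtain
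\begin{equation}\label{finalh}
L\,|dd^cv_J|\le CM_J\delta\le\tfrac12\mu^{-1}\delta^{1-1/n}\quad\text{on }X.
\end{equation}

We have $K^{-A}\le\mu^{4J}\le\delta^2$. So after rescaling by $(1,\mu^{-1})$, the bounds~(\ref{finalS}) and~(\ref{finalh}) allow us to apply Proposition~\ref{prop:pipes} to $v_J$ and $S_J$. Scaling back and using $dd^cS_J=P(v_J)-f$, we get a function $w'$ with
\[
\|w'\|_{C^2}\le C\mu^{-1}\delta^{-1/n},\qquad\|P(v_J+w')-f\|_{-2}\le C\mu^{-n}\delta.
\]
As $\delta=K^{-n}W^{-2J}$, the function $w=v_J-v+w'$ satisfies $\|w\|_{C^2}\le\mu^{-2}K$ and has error at most $\mu^{-n-1}K^{-n}$. Our choice of $J$ gives $\mu^{-n-1}\le K^\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Norms in this proof refer to the original metric and atlas. It suffices to approximate a smooth function $u_0$. Choose $a$ with $1/n<a<1-\alpha$, and note that $a<2/n$. Choose $0<\epsilon<na-1$, let $A$ be given by Proposition~\ref{prop:stage}, and choose $0<b\le1/A$ so small that
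\[
a(1+b)<1-\alpha,\qquad ab<1-2/n.
\]
Take $C_0\ge1$ with $\|P(u_0)-F(u_0)\|_{-2}\le C_0^n$. For a small $r_0>0$, put
\[
r_{q+1}=r_q^{1+b},\qquad K_q=r_q^{-b/n},\qquad M_q=C_0r_0^{-2/n}(r_0/r_q)^a.
\]
Then $r_q\le K_q^{-A}$ and $M_q\ge r_q^{-a}\ge K_q^A$. We construct smooth functions $u_q$ with
\begin{equation}\label{induction}
\|u_q\|_{C^2}\le M_q,\qquad\|P(u_q)-F(u_q)\|_{-2}\le M_q^nr_q^2,\qquad\|u_{q+1}-u_q\|_{C^0}\le M_{q+1}r_q^2.
\end{equation}
By interpolation, these bounds imply, for $\sigma\in\{0,\alpha\}$,
\begin{equation}\label{increments}
\|u_{q+1}-u_q\|_{C^{1,\sigma}}\le CM_{q+1}r_q^{1-\sigma}=CC_0\,r_0^{a-2/n}\,r_q^{1-\sigma-a(1+b)}.
\end{equation}
For $\sigma=0$ the sum over $q$ is at most $Cr_0^{1-2/n-ab}$, which tends to zero with $r_0$. In particular, all iterates stay within distance $1$ of $u_0$ in $C^0$, where $F$ is bounded and Lipschitz.

The first two bounds in~(\ref{induction}) hold for $q=0$ if $r_0$ is small. Assume them for some $q$, and drop the index $q$. Let $v=u_r$ be the mollification of $u$. Identify $2n$-forms with their densities, and let $f=e^{r^2\Delta}F(u)$, where $(\Delta s)\,\omega^n=dd^cs\wedge\omega^{n-1}$. Then $f=O_r(1)$. Also $\|f-F(u)\|_{-2}\le Cr^2$, because $f-F(u)=\Delta\int_0^{r^2}e^{t\Delta}F(u)\,dt$. By~(\ref{variation}) and~(\ref{moll}), the error $E=P(v)-f$ has integral zero and satisfies
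\[
E=O_r(M^n),\qquad\|E\|_{-2}\le CM^nr^2.
\]
The second derivatives of the heat kernel have $L^1$-norm at most $C/t$ for $t\le1$, and they decay exponentially for $t\ge1$. Hence $|e^{t\Delta}E|\le CM^n\min(1,r^2/t)\,e^{-ct}$. The solution $s=-\int_0^\infty e^{t\Delta}E\,dt$ of $\Delta s=E$ is therefore bounded by $CM^nr^2\log(1/r)$. Interior estimates on balls of radius $r$ show that $S=s\,\omega^{n-1}$ satisfies
\[
dd^cS=P(v)-f,\qquad S=O_r\big(M^nr^2\log(1/r)\big).
\]

Put $\bar M=M\log(1/r)$. After rescaling by $(r,\bar M)$, the hypotheses of Proposition~\ref{prop:stage} hold with constants independent of $q$ and $r_0$. Scaling its conclusion back gives a smooth function $u_{q+1}$ with
\[
r^{-2}\|u_{q+1}-u\|_{C^0}+\|u_{q+1}\|_{C^2}\le C\bar MK^{1+\epsilon},\qquad\|P(u_{q+1})-f\|_{-2}\le\bar M^nr^2K^{-n+\epsilon}.
\]
Since $F$ is Lipschitz and $M\ge K^2$, we also have
\[
\|f-F(u_{q+1})\|_{-2}\le C\bar MK^{1+\epsilon}r^2\le\bar M^nr^2K^{-n+\epsilon}.
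\]
On the other hand,
\[
M_{q+1}=MK^{na},\qquad M_{q+1}^nr_{q+1}^2=M^nr^2K^{-n+n(na-1)}.
\]
As $\epsilon<na-1$ and $\log(1/r)=(n/b)\log K$, the constants and logarithms are absorbed when $r_0$ is small. This closes the induction.

By~(\ref{increments}), $u_q$ converges in $C^{1,\alpha}$ to a function $u$, which is as close to $u_0$ in $C^1$ as we wish. Since $na<2$, we have $M_q^nr_q^2\to0$. Lemma~\ref{lem:extension} and~(\ref{induction}) now give $P(u)=F(u)$.
\end{proof}

\begin{remark}
The assumption $n\ge4$ is essential to the proof in two places. The inequality $4n-1<n^2$ lets us avoid forms of rank at most one in Lemma~\ref{lem:tracefree}. The inequality $3<n$ lets us separate the three-dimensional subspaces that contain the isotropic surfaces.
\end{remark}

\section{An obstruction}\label{sec:obstruction}

We finish by showing that the exponent in Theorem~\ref{thm:main} cannot be raised by more than $1/(n(n+1))$. Let $X$ be Fano, with $\omega$ and $\nu$ as in~(\ref{ke}). For a holomorphic vector field $V$ of type $(1,0)$, define $\theta$ by $\mathcal L_V\nu=-\theta\nu$. Since the Ricci form of $\nu$ is $\omega$, we have $\iota_V\omega=i\bar\partial\theta$. Up to sign, the Futaki invariant~\cite{futaki} of $V$ is $\int_X\theta\,\omega^n$.

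\begin{theorem}\label{thm:futaki}
If~(\ref{ke}) has a solution $u\in C^{1,\alpha}(X)$ with $\alpha>1-\frac1{n+1}$, then the Futaki invariant of $X$ vanishes.
\end{theorem}
\begin{proof}
For smooth $\varphi$, put $\omega_\varphi=\omega+dd^c\varphi$ and $\theta_\varphi=\theta+V\varphi$, so that $\iota_V\omega_\varphi=i\bar\partial\theta_\varphi$. We use the classical identity
\begin{equation}\label{invariant}
\int_X\theta_\varphi\,\omega_\varphi^n=\int_X\theta\,\omega^n,
\end{equation}
which does not require positivity of $\omega_\varphi$. Indeed, after an integration by parts, the derivative of the left-hand side in a direction $\psi$ is
\[
\int_X(V\psi)\,\omega_\varphi^n-n\,i\partial\psi\wedge\bar\partial\theta_\varphi\wedge\omega_\varphi^{n-1}=\int_X\iota_V(\partial\psi\wedge\omega_\varphi^n)=0.
\]

Apply~(\ref{invariant}) with $\varphi=u_\epsilon$. By~(\ref{moll}), $|D^2\theta_{u_\epsilon}|\le C\epsilon^{\alpha-2}$. Hence~(\ref{rate}) and the equation give
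\[
\Big|\int_X\theta\,\omega^n-\int_X\theta_{u_\epsilon}e^{-u}\nu\Big|\le C\epsilon^{2-n(1-\alpha)}\epsilon^{\alpha-2}=C\epsilon^{(n+1)\alpha-n},
\]
which tends to zero. Since $u_\epsilon\to u$ in $C^1$, we conclude that
\[
\int_X\theta\,\omega^n=\int_X(\theta+Vu)e^{-u}\nu=-\int_X\mathcal L_V(e^{-u}\nu)=0.\qedhere
\]
\end{proof}

The blow-up of $\mathbb P^2$ at one point has nonzero Futaki invariant, and so does its product with $\mathbb P^{n-2}$. For $n\ge4$, the K\"ahler--Einstein equation on this manifold has a dense set of $C^{1,\alpha}$ solutions modulo constants when $1-\frac2n<\alpha<1-\frac1n$, and it has none when $\alpha>1-\frac1{n+1}$.

\end{document}
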